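# Regularity and breakdown at the axis for the Einstein–Vlasov system in spherical symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** Moschidis proved that a smooth spherically symmetric solution of the Einstein–massless Vlasov system extends past a point of the axis if the ratio $2m/r$ is small in the past of that point. His proof requires $2m/r<10^{-3}$. We show that $2m/r<3/8$ suffices, for every cosmological constant. Under the same condition, momenta and curvature stay bounded for massive particles as well. We then show that $3/8$ cannot be replaced by any number larger than $2/3$. For each $\delta>2/3$, we construct a massless solution which arises from $C^\infty$ data of compact momentum support and forms a curvature singularity on the axis, although $2m/r<\delta$ in the whole past of the singularity.

## 1 Introduction

A self-gravitating gas of collisionless particles of rest mass $M\ge0$ is described by the Einstein–Vlasov system
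$$
Ric_{\alpha\beta}-\tfrac12Rg_{\alpha\beta}+\Lambda g_{\alpha\beta}=8\pi T_{\alpha\beta}[f],\qquad \mathcal L^{(g)}f=0. \tag{1.1}
$$
Here $f\ge0$ is a function on the future mass shell and $\mathcal L^{(g)}$ generates the geodesic flow.

For large spherically symmetric data, the main difficulty lies at the axis $\{r=0\}$. Rein–Rendall [7] showed, for $M>0$ and $\Lambda=0$, that solutions persist while the particle momenta stay bounded. Rein–Rendall–Schaeffer [8] and Dafermos–Rendall [3] proved that a first singularity in the untrapped region must lie on the axis. Andréasson [1] excluded such singularities for purely ingoing matter with angular momentum bounded below, as long as the Hawking mass $m$ satisfies $2m/r\le2/3$.

For general massless data, Moschidis [5, Theorems 1.2 and 5.1] proved a scale invariant extension principle, analogous to that of Christodoulou [2] for the scalar field. It says that the solution extends past a point $O$ of the axis if $\limsup 2m/r<\delta_0$ as $O$ is approached from its past. His proof takes $\delta_0\le10^{-3}$, and allows $\delta_0=1/3$ when the angular momenta are bounded away from zero. This principle underlies the continuation theory used in his proof of the instability of Anti-de Sitter (AdS) spacetime [6].

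In the opposite direction, Martín-García–Gundlach [4] computed self-similar singular massless solutions numerically, and found that $f$ is unbounded for their solutions. Rendall–Velázquez [9, 10] constructed singular solutions rigorously, with $f$ a measure concentrated on a hypersurface. Neither class arises from smooth data, so these examples do not show that any smallness of $2m/r$ is needed.

In this paper, we raise the constant $\delta_0$ to $3/8$ and prove that it cannot exceed $2/3$.

### 1.1 Statement of the main results

We use double null coordinates $(u,v)$ in which the axis is $\{u=v\}$. For $u_1<u_2$, set
$$
O=(u_2,u_2),\qquad \mathcal D=\{u_1\le u\le v\le u_2\}\setminus\{O\}.
$$

#### 1.1.1 Continuation criteria

**Theorem 1.1.** *Let $\Lambda\in\mathbb R$ and $M\ge0$. Consider a smooth spherically symmetric solution of (1.1) on $\mathcal D$ with bounded momentum support on $\{u=u_1\}$. If*
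$$
\limsup_{\mathcal D\ni(u,v)\to O}\frac{2m}{r}<\frac38, \tag{1.2}
$$
*then the particle momenta and the curvature remain bounded near $O$. If $M=0$, the solution extends smoothly to a neighborhood of $O$.*

Theorem 3.1 is the precise version. It needs no condition on the angular momenta, and it improves both constants of [5]. For $M>0$ we prove only the bounds, and do not carry out the higher regularity argument.

**Corollary 1.1.** *In the continuation criterion [5, Corollary 1.1] for asymptotically AdS solutions with reflecting boundary conditions, the smallness hypothesis at the axis can be replaced by (1.2).*

This is stated in full as Corollary 3.1.

#### 1.1.2 A singularity arising from smooth data

**Theorem 1.2.** *Let $\Lambda=M=0$ and $\delta>2/3$. There is a $C^\infty$ spherically symmetric solution of (1.1) on $\mathcal D$, with compact momentum support on $\{u=u_1\}$, such that $\sup_{\mathcal D}2m/r<\delta$ and $Ric_{\alpha\beta}Ric^{\alpha\beta}$ is unbounded near $O$.*

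Theorem 4.1 is the precise version. Together, the two theorems place the optimal absolute constant in the extension principle of [5] in the interval $[3/8,2/3]$. We do not determine its value, and we make no claim that the singularity is naked.

### 1.2 Outline of the paper

- Section 2 collects the equations.
- Section 3 proves Theorem 1.1 and Corollary 1.1. As in [1, 5], momenta are controlled through the curvature of the quotient metric. The new ingredients are two nonlocal weights, one for each null direction. They show that ingoing particles have energy $O(r^{-K})$ with $K<1/2$. Since $f$ is bounded, this forces $2m/r\to0$.
- Section 4 proves Theorem 1.2. The self-similar ansatz, its constants of motion and the freedom in distributing angular momentum come from [4]. Shooting in the amplitude from a flat interior is the method of [9]. The new point is that, for suitable smooth profiles, the critical amplitude makes the past light cone of $O$ a *degenerate* similarity horizon. The incoming matter then vanishes there to infinite order.

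## 2 The Einstein–Vlasov system in double null coordinates

### 2.1 The field equations

Write $g=-\Omega^2du\,dv+r^2g_{\mathbb S^2}$ and set
$$
A=\frac{\Omega^2}{r^2},\quad \lambda=\partial_v\log r,\quad \nu=-\partial_u\log r,\quad \sigma=1-\frac{2m}r=\frac{4\lambda\nu}{A},\quad \tilde m=m-\frac{\Lambda r^3}{6}.
$$
In an orthonormal frame, $T_{\alpha\beta}=\int fp_\alpha p_\beta\,d^3p/p^0$. Let $S$ be the trace of $T$ over the spheres of symmetry. The Einstein equations (compare [5, Section 2.4]) are
$$
\partial_u(\Omega^{-2}\partial_ur)=-4\pi r\Omega^{-2}T_{uu},\qquad \partial_v(\Omega^{-2}\partial_vr)=-4\pi r\Omega^{-2}T_{vv}, \tag{2.1}
$$
$$
\partial_u\lambda=-\partial_v\nu=\tfrac14A(2\sigma-1+\Lambda r^2)+4\pi T_{uv}, \tag{2.2}
$$
$$
\partial_u\partial_v\log A=\tfrac12A(2-3\sigma-\Lambda r^2)-16\pi T_{uv}-2\pi\Omega^2S. \tag{2.3}
$$
We have $T(X,X)\ge0$ for every vector $X$. Also $0\le\Omega^2S\le4T_{uv}$, with equality on the right if $M=0$.

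Where $\lambda,\nu>0$, we use the frame
$$
e_0=\frac{\sqrt\sigma}{2r}\Big(\frac{\partial_v}{\lambda}+\frac{\partial_u}{\nu}\Big),\qquad e_1=\frac{\sqrt\sigma}{2r}\Big(\frac{\partial_v}{\lambda}-\frac{\partial_u}{\nu}\Big).
$$
With $l$ denoting angular momentum, the energy density is
$$
\rho=T(e_0,e_0)=\frac{2\pi}{r^2}\iint f\,p^0\,dp^1\,l\,dl. \tag{2.4}
$$
Each of $T_{uu}/\nu^2$, $T_{uv}/(\lambda\nu)$ and $T_{vv}/\lambda^2$ lies in $[0,4r^2\rho/\sigma]$. Consequently
$$
0\le\partial_v\tilde m=2\pi\sigma r\Big(\frac{T_{vv}}\lambda+\frac{T_{uv}}\nu\Big)\le16\pi r^2\rho\,\partial_vr. \tag{2.5}
$$

### 2.2 The geodesic flow

A dot denotes the derivative along a particle trajectory with respect to its affine parameter $s$. Put $a=r\lambda p^v$ and $b=r\nu p^u$. Then
$$
\dot r=a-b=\sqrt\sigma\,p^1,\qquad a+b=\sqrt\sigma\,p^0,\qquad 4ab=\sigma\Big(M^2+\frac{l^2}{r^2}\Big). \tag{2.6}
$$
The geodesic equation for $p_v=-\frac12\Omega^2p^u$ reads
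$$
\frac{d}{ds}\log(\Omega^2p^u)=p^v\partial_v\log A+\frac{\sigma M^2}{2rb}. \tag{2.7}
$$
Inserting (2.1)–(2.2) in $\ddot r=\nabla^2r(p,p)$, we also find
$$
\ddot r=\frac{l^2}{r^3}\Big(1-\frac{3\tilde m}r\Big)-M^2\Big(\frac{\tilde m}{r^2}-\frac{\Lambda r}3\Big)-4\pi r\,T(p^\perp,p^\perp), \tag{2.8}
$$
where $p^\perp=p^u\partial_u-p^v\partial_v$.

### 2.3 The class of solutions

**Definition 2.1.** A *regular solution on $\mathcal D$* is a smooth solution on a neighborhood of $\mathcal D$ in $\{u\le v\}$, with smooth axis in the sense of [5, Definition 3.1], for which $f$ is bounded and has bounded momentum support on $\mathcal D\cap\{u=u_1\}$.

A trajectory through a point of $\mathcal D$, followed backwards, stays in a compact subset of $\mathcal D$ until it reaches $\{u=u_1\}$. Hence $f$ is bounded on $\mathcal D$, and its momentum support is bounded over compact subsets. In particular, we are free to increase $u_1$.

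We will use the following result.

**Theorem 2.1** (Moschidis [5, Theorem 5.1]). *There is $\delta_0>0$ with the following property. Consider a regular solution on $\mathcal D$ with $M=0$ and $\partial_ur<0$ on $\{u=u_1\}$. If the upper limits of $2m/r$ and $2\tilde m/r$ at $O$ are less than $\delta_0$, then the solution extends smoothly, with smooth axis, to a neighborhood of $O$.*

## 3 Extension principles

### 3.1 Extension along the axis when $2m/r<3/8$

**Theorem 3.1.** *Let $M\ge0$ and $\Lambda\in\mathbb R$, and consider a regular solution on $\mathcal D$ satisfying (1.2).*

1. *Near $O$, the energy $p^0$ is bounded on the support of $f$. The functions $\rho$ and $m/r^3$ are bounded there, and so are the curvature components in orthonormal frames containing $e_0,e_1$.*
2. *If $M=0$, the solution extends smoothly, with smooth axis, to a neighborhood of $O$.*

**Proof.** Implied constants may depend on the solution, but not on the point or the trajectory considered. We fix
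$$
\epsilon=10^{-4},\qquad c=0.503,\qquad K=0.498.
$$

*Step 1: Preliminary bounds.* Increase $u_1$ so that $\sup_{\mathcal D}2m/r<3/8$. Then $\partial_ur$ and $\partial_vr$ do not vanish, so they keep their signs at the axis: $\lambda,\nu>0$. By (2.5), $\tilde m\ge0$.

By (2.1), the function $4\partial_vr/\sigma=\Omega^2/(-\partial_ur)$ is nonincreasing in $u$. Thus $\partial_vr\lesssim\sigma\le1+|\Lambda|r^2$, and so $r\to0$ at $O$. After increasing $u_1$ again, the function $\bar\sigma=\sigma-|\Lambda|r^2$ satisfies
$$
\tfrac58\le\bar\sigma\le1,\qquad \bar\sigma\le\sigma\le\bar\sigma+\epsilon.
$$
Equations (2.2)–(2.3) and $0\le\Omega^2S\le4T_{uv}$ now give
$$
\partial_u\lambda=-\partial_v\nu\ge\tfrac14A(2\bar\sigma-1)>0, \tag{3.1}
$$
$$
\partial_u\partial_v\log(r^6A)\ge\tfrac12A(3\bar\sigma-1), \tag{3.2}
$$
$$
\partial_u\partial_v\log(A/r)\le\tfrac14A(5-8\bar\sigma)\le0. \tag{3.3}
$$

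*Step 2: A weight on outgoing cones.* Define
$$
I(u,v)=\int_u^v r^6A\,(u,v')\,dv'.
$$
By (3.1),
$$
\partial_v(r^6\nu)\le\tfrac14r^6A(6\sigma-2\bar\sigma+1)\le\tfrac14(5+6\epsilon)r^6A.
$$
On the other hand, $r^6A=\frac15\partial_v(r^5)\cdot\Omega^2/\partial_vr$, and the last factor is nondecreasing in $v$ by (2.1). Integrating both relations from the axis, we obtain
$$
\frac4{5+6\epsilon}\le\frac I{r^6\nu}\le\frac4{5\sigma},\qquad\text{and hence}\qquad \partial_v\log I\le(5+6\epsilon)\frac\lambda\sigma. \tag{3.4}
$$

The main estimate for $I$ is
$$
\partial_u\log(I/A)\le-(6+c)\nu. \tag{3.5}
$$
To prove it, fix $(u,v)$ with $u<v$ and let $\nu_0=\nu(u,v)$. Parametrize the segment $\{u\}\times(u,v]$, from its outer end towards the axis, by
$$
x(v')=\frac1{2\nu_0}\int_{v'}^vA\,dv''\in[0,\infty).
$$
On this segment put
$$
P=\frac{2\nu}{\nu_0},\qquad Z(x)=\int_0^x(3\bar\sigma-1)\,dx'.
$$
Then $(r^6)_x=-6\sigma r^6/P$. By (3.1) and $\bar\sigma\ge5/8$, we have $P_x\ge2\bar\sigma-1\ge\frac27Z_x$. Therefore $P\ge\frac27(7+Z)$.

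By (3.2), the value of $\partial_u\log(r^6A)$ at $x$ is at most its value at $(u,v)$ minus $\nu_0Z(x)$. Differentiating $I$ under the integral sign, where the boundary term at the axis vanishes, gives
$$
\partial_u\log(I/A)\le-6\nu_0-\nu_0\,\frac{\int_0^\infty Zr^6\,dx}{\int_0^\infty r^6\,dx}.
$$
It remains to show that the quotient is at least $c$.

Let $h(Z)=Z(9-Z)/30$ for $Z\le9/2$, and $h(Z)=27/40$ for $Z\ge9/2$. This function is $C^1$, nonnegative and nondecreasing. Hence
$$
Z+r^{-6}\big(r^6Ph(Z)\big)_x\ \ge\ \Big[Z-(4\bar\sigma+1)h+\tfrac27(7+Z)(3\bar\sigma-1)h'\Big]-6\epsilon h. \tag{3.6}
$$
The bracket is affine in $\bar\sigma$. For $Z\le9/2$, its values at $\bar\sigma=5/8$ and $\bar\sigma=1$ are, respectively,
$$
\frac{63-11Z+12Z^2}{120}\ge\frac{63-\frac{121}{48}}{120}>0.5039,
$$
$$
\frac{252-125Z+27Z^2}{210}\ge\frac{252-\frac{15625}{108}}{210}>0.51.
$$
For $Z\ge9/2$ it is at least $9/8$. Since $6\epsilon h<0.0005$, the right side of (3.6) exceeds $c$.

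Multiply (3.6) by $r^6$ and integrate. The function $r^6Ph(Z)$ vanishes at $x=0$ and at the axis, so $\int Zr^6dx\ge c\int r^6dx$. This proves (3.5).

*Step 3: A weight on ingoing cones.* Define
$$
B=\frac\lambda\sigma=\frac A{4\nu},\qquad B^\sharp(u,v)=\max_{u_1\le u'\le u}B(u',v).
$$
The function $B^\sharp$ is locally Lipschitz off the axis. Since $\lambda$ increases with $u$, we have $B\le B^\sharp\le\frac85\lambda\le2B$.

By (3.1), at every point off the axis,
$$
\partial_v\log B\ge\partial_v\log(A/r)+\lambda+(2\bar\sigma-1)B\ge\partial_v\log(A/r)+\tfrac78B.
$$
Apply this at a point $(u^*,v)$ where the maximum defining $B^\sharp(u,v)$ is attained. By (3.3) and maximality, the right side at $(u^*,v)$ is at least its value at $(u,v)$.

At later points $(\bar u,\bar v)$ of a trajectory through $(u,v)$, we have $B^\sharp(\bar u,\bar v)\ge B(u^*,\bar v)$. It follows that, for almost every $s$,
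$$
\frac d{ds}\log B^\sharp\ge p^v\Big(\partial_v\log A-\lambda+\frac{7\lambda}{8\sigma}\Big). \tag{3.7}
$$

*Step 4: Two monotone quantities.* By continuity, it suffices to bound trajectories in $\{f>0\}$ with $l>0$. These avoid the axis and have $a,b>0$.

Choose $b_*>0$ larger than all values of $b$ on the initial support, and such that $\sigma M^2\le2\epsilon b_*^2$ on $\mathcal D$. Set
$$
b_1=\frac{\Omega^2p^u}{4rB^\sharp}=\frac B{B^\sharp}\,b,\qquad b_2=\frac{I\,\Omega^2p^u}{r^7A}=\frac I{r^6\nu}\,b.
$$
Both are comparable to $b$. While $b\ge b_*$, the last term of (2.7) is at most $\epsilon b/r$. Then (3.4), (3.5) and (3.7) give
$$
r\frac d{ds}\log b_1\le(1+\epsilon)b-\frac{7a}{8\sigma}, \tag{3.8}
$$
$$
r\frac d{ds}\log b_2\le(1-c+\epsilon)b+\Big(\frac{5+6\epsilon}\sigma-7\Big)a. \tag{3.9}
$$
If also $a\le\epsilon b$, the right side of (3.9) is at most $(1-c+3\epsilon)b\le K(b-a)=-K\dot r$. Thus
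$$
r^Kb_2\ \text{ is nonincreasing while } b\ge b_* \text{ and } a\le\epsilon b. \tag{3.10}
$$
Next, add $6/7$ of (3.8) to $1/7$ of (3.9). Because $(5+6\epsilon)/7<3/4$, the result is at most $(1+\epsilon-c/7)b-a\le\frac{13}{14}(b-a)$. Thus
$$
r^{13/14}\,b_1^{6/7}b_2^{1/7}\ \text{ is nonincreasing while } b\ge b_*. \tag{3.11}
$$

*Step 5: Ingoing particles.* We claim that
$$
b\lesssim r^{-K}\quad\text{whenever }\dot r\le0. \tag{3.12}
$$
Let $\dot r(s_2)\le0$. We may assume that $b(s_2)>b_*$. Let $s_0$ be the last time before $s_2$ at which $b=b_*$. Let $s_1$ be the first time in $[s_0,s_2]$ at which $a\ge\epsilon b$, or $s_1=s_2$ if there is none. Write $r_i=r(s_i)$.

By (3.10), $b(s_1)\lesssim r_1^{-K}$. This proves the claim if $s_1=s_2$.

Otherwise, (2.6) gives $4\epsilon b^2\le2\epsilon b^2+\sigma l^2/r^2$ at $s_1$, so $b(s_1)\lesssim l/r_1$. At $s_2$ we have $a\le b$, so $l/r_2\lesssim b(s_2)$. By (3.11),
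$$
\frac l{r_2}\lesssim b(s_2)\lesssim\Big(\frac{r_1}{r_2}\Big)^{13/14}b(s_1)\lesssim\Big(\frac{r_1}{r_2}\Big)^{13/14}\frac l{r_1}.
$$
Hence $r_1\lesssim r_2$. It follows that $b(s_2)\lesssim(r_1/r_2)^{13/14-K}r_2^{-K}\lesssim r_2^{-K}$, as claimed.

*Step 6: Decay of the mass ratio.* Let $q^2=\dot r^2+l^2/r^2$. By (2.8), $\ddot r\le l^2/r^3+M^2|\Lambda|r/3$. Therefore
$$
q^2-\tfrac13M^2|\Lambda|r^2\ \text{ is nonincreasing while }\dot r\ge0. \tag{3.13}
$$
Where $\dot r\le0$, (3.12) gives $q\lesssim r^{-K}\le(q/l)^K$. In other words,
$$
q\lesssim l^{-\alpha},\qquad \alpha=\frac K{1-K}<1.
$$
The same bound holds initially, since $q$ and $l$ are bounded there. By (3.13), it then holds along the whole trajectory.

On the support of $f$ we thus have $|p^1|\le p^0\lesssim l^{-\alpha}$. Since $l/r\le q$, we also have $l\lesssim r^{1-K}$. As $f$ is bounded, (2.4) yields
$$
r^2\rho\lesssim\int_0^{Cr^{1-K}}l^{1-2\alpha}\,dl\lesssim r^\gamma,\qquad \gamma=2-4K>0.
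$$
By (2.5), $\tilde m/r\lesssim r^\gamma$. Hence $2\tilde m/r$ and $2m/r$ tend to zero at $O$. If $M=0$, Theorem 2.1 now gives assertion 2.

*Step 7: Bounded momenta.* Since $b=\Omega^2p^u/(4rB)$, equations (2.1) and (2.7) give
$$
r\frac d{ds}\log b=\frac{4\pi T_{uu}}{\nu^2}\,b-\Big(1+\frac{\partial_u\lambda}{\lambda\nu}\Big)a+\frac{\sigma M^2}{2b}.
$$
By Step 6 and (3.1), the right side is at most $C_1r^\gamma(a+b)-2a+\sigma M^2/(2b)$ for some constant $C_1$.

Increase $u_1$ so that $4C_1r^\gamma\le1$, and enlarge $b_*$ accordingly. While $b\ge b_*$, we have $\sigma M^2/(2b)\le\min\{2a,\epsilon b\}$. Therefore
$$
r\frac d{ds}\Big(\log b+\frac{3C_1}\gamma r^\gamma\Big)\le C_1r^\gamma(4a-2b)-2a+\min\{2a,\epsilon b\}\le0,
$$
as one sees by treating $2a\le b$ and $2a>b$ separately.

Thus $b$ is bounded. This bounds $q$ where $\dot r\le0$, and then everywhere by (3.13). Hence $p^0$ is bounded, and (2.4)–(2.5) bound $\rho$ and $m/r^3$. In the stated frames, the curvature components are linear combinations of $m/r^3$, $\Lambda$ and the components of $T$. This proves assertion 1. ∎

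### 3.2 An extension principle for asymptotically AdS solutions

**Corollary 3.1.** *Let $M=0$ and $\Lambda<0$. Consider a smooth solution on*
$$
\mathcal U_{u_*}=\{0\le u<u_*,\ u<v<u+v_{\mathcal I}\}
$$
*with smooth axis, smooth conformal infinity, reflecting boundary conditions and initially bounded support in phase space, as defined in [5]. Assume that*
$$
\sup_{\mathcal U_{u_*}}\frac{2m}r<1,\qquad \limsup_{(u,v)\to(u_*,u_*),\ v\le u_*}\frac{2m}r<\frac38.
$$
*Then the solution extends, in the same class, to $\mathcal U_{\bar u}$ for some $\bar u>u_*$.*

**Proof.** Corollary 5.1 of [5] is this statement with a smallness condition in place of the second inequality. Its proof uses that condition only to extend the solution to a neighborhood of $(u_*,u_*)$. Theorem 3.1 supplies this extension. The remaining steps, which apply [5, Propositions 5.1 and 5.2] away from the axis and at infinity, are unchanged. ∎

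## 4 A self-similar singularity with smooth initial data

Throughout this section, $\Lambda=M=0$.

**Theorem 4.1.** *For every $\delta>2/3$, there is a regular solution on a domain $\mathcal D$ such that:*

1. *$\sup_{\mathcal D}2m/r<\delta$;*
2. *the solution is flat near each point of the axis in $\mathcal D$;*
3. *over each compact subset of $\mathcal D$, the support of $f$ is compact and avoids $p=0$;*
4. *$Ric_{\alpha\beta}Ric^{\alpha\beta}\to\infty$ along a timelike curve tending to $O$.*

Fix numbers $1<A_-<A_+<3$ with
$$
\frac12\Big(1+\frac1{A_-}\Big)<\delta,\qquad \frac6{A_+}>1+\frac3{A_-}. \tag{4.1}
$$
To do so, take $A_-$ close to $3$ and then $A_+$ close to $A_-$. Fix a smooth function $F$ which is positive on $(A_-,A_+)$ and zero elsewhere. Fix also $0\le\varrho\in C_c^\infty((1,2))$ with $\int\varrho(l)\,l^3dl=1$.

### 4.1 The reduced system

We look for a metric
$$
g=r^2\big[A(z)(-d\tau^2+dz^2)+g_{\mathbb S^2}\big],\qquad r=e^{-\tau+\psi(z)},\qquad \tau\in\mathbb R,\ z>0.
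$$
The null coordinates are $u=\tau-z$ and $v=\tau+z$. With a prime denoting $d/dz$, put
$$
y=\psi',\qquad H=-\frac{A'}{2A},\qquad\text{so that}\qquad \sigma=\frac{y^2-1}A.
$$
For $A\ge A_+$ we take Minkowski space:
$$
A=\sinh^{-2}z,\qquad \psi=\log\sinh z,\qquad y=H=\sqrt{1+A}.
$$
We require $H>0$, so that $A$ can serve as the independent variable.

A null geodesic with $l>0$ has radial momentum covector $l(-E\,d\tau+w\,dz)$, where $E=\sqrt{A+w^2}$. After reparametrization, it is an integral curve of
$$
E\partial_\tau+\mathcal X,\qquad \mathcal X=w\partial_z+AH\partial_w.
$$
We have $\mathcal XE=0$ and $\mathcal X\Theta=E$, where
$$
\Theta(A,w)=E\int_0^w\frac{d\bar w}{(E^2-\bar w^2)\,H(E^2-\bar w^2)}.
$$
Thus $E$ and $\tau_0=\tau-\Theta$ are conserved. For any amplitude $\kappa\ge0$, the function
$$
f=\frac\kappa{8\pi^2}\,F(E^2)\,e^{-2\tau_0}\,(1+\tau_0^2)^4\,\varrho\big((1+\tau_0^2)l\big) \tag{4.2}
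$$
therefore solves the Vlasov equation.

Define $G=\kappa F(E^2)e^{2\Theta-2\psi}$ and
$$
N=\int_{\mathbb R} G\,\frac{dw}E,\qquad J=\int_{\mathbb R} Gw\,dw,\qquad \Pi=\int_{\mathbb R} Gw^2\,\frac{dw}E.
$$
Since $d^3p/p^0=2\pi r^{-2}\,l\,dl\,dw/E$, integrating (4.2) in $l$ gives
$$
16\pi T_{uu}=2\Pi+AN+2J,\qquad 16\pi T_{vv}=2\Pi+AN-2J,\qquad 16\pi T_{uv}=AN.
$$
We impose the *reduced system*
$$
y=\sqrt{1+A+2\Pi+J^2}-J,\qquad H=y-J. \tag{4.3}
$$
In particular,
$$
y^2+2yJ=1+A+2\Pi. \tag{4.4}
$$

**Lemma 4.1.** *The system (4.3) has a unique local solution continuing the Minkowski solution below $A_+$. It can be continued towards smaller $A>0$ as long as $y$ and $1/H$ stay bounded, and it depends continuously on $\kappa$. It is smooth, the pair $(g,f)$ solves (1.1), and*
$$
y'=A(1-N)-2(y^2-1), \tag{4.5}
$$
$$
\frac{d(H^2)}{dA}=3\sigma+3N-2, \tag{4.6}
$$
$$
\sigma'=2y(1-N)-2(y+J)\sigma. \tag{4.7}
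$$

**Proof.** We have
$$
\psi(A)=\psi(A_+)+\int_A^{A_+}\frac{y\,d\bar A}{2\bar AH},\qquad |\Theta|=\frac E2\int_A^{E^2}\frac{d\bar A}{\bar AH(\bar A)\sqrt{E^2-\bar A}}.
$$
The integrals $J$ and $\Pi$ contain the factor $|w\,dw|=\frac12d(E^2)$, against which the square root singularity is integrable.

Consider two choices of $(\kappa,y,H)$ for which $\kappa$, $y$, $1/H$ and $1/A$ are bounded. By Fubini's theorem, their differences satisfy
$$
|\Delta J|(A)+|\Delta\Pi|(A)\lesssim|\Delta\kappa|+\int_A^{A_+}\big(|\Delta y|+|\Delta H|\big)\,d\bar A. \tag{4.8}
$$
So (4.3) is a Volterra system with a Lipschitz right side. Picard iteration and Grönwall's inequality give existence, uniqueness, continuation and continuous dependence for continuous $(y,H)$.

Next, $\mathcal XG=2(E-yw)G$. Integrating against $dw$ and $w\,dw/E$ gives
$$
J'=2(\Pi+AN)-2yJ,\qquad \Pi'=2J-2y\Pi+AHN. \tag{4.9}
$$
These identities do not use (4.3), so they extend from smooth to continuous $(y,H)$ by approximation. If $y,H\in C^k$, the substitution $\bar w=tw$ shows that $\Theta\in C^k$, hence $N,J,\Pi\in C^k$. Then (4.9) and (4.3) give $y,H\in C^{k+1}$. The solution is therefore smooth.

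Differentiate (4.4), insert (4.9), and eliminate $\Pi$ by (4.4). The result is
$$
2(y+J)y'=2(y+J)\big[A(1-N)-2(y^2-1)\big],
$$
which is (4.5). Then $H'=y'-J'=A(2-3\sigma-3N)$, which is (4.6). Differentiating $\sigma=(y^2-1)/A$ gives (4.7).

For our ansatz, (2.2) is equivalent to (4.5) and (2.3) to the formula for $H'$. The constraints (2.1) read
$$
y'-(y\pm1)^2+2H(y\pm1)=-(2\Pi+AN\pm2J).
$$
After substituting (4.5) and $H=y-J$, both reduce to (4.4). ∎

### 4.2 The critical amplitude

Let $(A_\kappa,\infty)$, with $A_\kappa\ge0$, be the largest interval on which the solution exists with $H>0$ and $y>1$. Call $\kappa$ *admissible* if $A_\kappa=0$. The value $\kappa=0$ is admissible.

Since $\Theta$ is odd in $w$ and has the sign of $w$, we have $J\ge0$. Then (4.7) gives $\sigma\le1$. Together with (4.4), this yields on $(A_\kappa,\infty)$
$$
0\le J<y\le\sqrt{1+A},\qquad 0\le\Pi\le1+A. \tag{4.10}
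$$
The support of $F$ and the Cauchy–Schwarz inequality give
$$
A_-N\le\Pi+AN\le A_+N,\qquad J^2\le\Pi(\Pi+AN). \tag{4.11}
$$

The next lemma uses the condition $A_+<3$.

**Lemma 4.2.** *On each compact subinterval of $\{0<A\le3\}$, the function $H$ has a positive lower bound which is uniform over admissible $\kappa$.*

**Proof.** Fix $\beta\in(0,1)$. We claim that there is $\eta>0$, independent of $\kappa$, such that
$$
3\sigma+3N-2\ge\eta\qquad\text{wherever }\beta\le A\le3\text{ and }H\le\eta.
$$
Suppose not. Passing to a limit, we obtain numbers satisfying (4.4) and (4.11), with
$$
0<A\le3,\qquad J=y\ge1,\qquad \Pi\ge0,\qquad N\le\tfrac23-\sigma.
$$
Put $d=\frac13-\sigma$. Then
$$
\Pi=1-\tfrac32Ad,\qquad J^2=1+\tfrac13A-Ad,\qquad N\le\tfrac13+d.
$$
The inequality $\Pi\le(3-A)N$ gives $A/3\le(3+A/2)d$, so $d>0$. Also $\Pi+AN\le J^2+\frac12Ad$. Hence
$$
J^2\le\Pi(\Pi+AN)\le J^2-\tfrac12Ad\,(3J^2-1)-\tfrac34A^2d^2<J^2.
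$$
This contradiction proves the claim.

Suppose now that $H<\min\{\eta,\sqrt{\eta\beta}\}$ at a point of $[2\beta,3]$. By (4.6) and the claim, $H^2$ decreases at rate at least $\eta$ as $A$ decreases. It then reaches zero before $A=\beta$, so $\kappa$ is not admissible. ∎

**Proposition 4.1.** *There is a largest admissible amplitude $\kappa_*$, and it is positive. For $\kappa=\kappa_*$,*
$$
H^2\asymp A\asymp z^{-2}\quad\text{as }z\to\infty,\qquad\text{and}\qquad \sup\frac{2m}r\le\frac12\Big(1+\frac1{A_-}\Big).
$$

**Proof.** *The admissible set is compact.* By Lemma 4.2 and (4.10), the value of $\psi$ at $A=1$ is bounded uniformly over admissible $\kappa$. Since $\Theta\ge0$ for $w\ge0$, we get $\kappa\lesssim\Pi|_{A=1}\le2$. So the set is bounded.

If admissible values $\kappa_n$ converge, then Lemma 4.2 and (4.8) show that the solutions converge locally uniformly on $\{A>0\}$. The limit is a solution with $H>0$ and $y\ge1$. Suppose that $y=1$ somewhere. Then $y'=0$ there, so $N=1$ by (4.5). Now (4.4) gives
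$$
0=2\Pi+AN-2J=\int G\,(E-w)^2\,\frac{dw}E,
$$
which is incompatible with $N=1$. Hence the set is closed, and it has a maximum $\kappa_*$.

*At $\kappa_*$, the function $H$ tends to zero.* Let $A\le(A_--1)/4$. For every $\kappa$, (4.10)–(4.11) give
$$
N\le\frac{1+A}{A_--A}<1.
$$
In this range, (4.5)–(4.6) therefore imply
$$
\Big|\frac{d(H^2)}{dA}\Big|\le4,\qquad y'\ge-6(y-1). \tag{4.12}
$$
So, for $\kappa=\kappa_*$, the function $H$ has a limit as $A\to0$.

Suppose the limit is positive. Choose $A_1$ in the above range with $H^2(A_1)>5A_1$. For $\kappa$ slightly larger than $\kappa_*$, the solution exists on $[A_1,\infty)$ with $H>0$, $y>1$ and $H^2(A_1)>5A_1$. By (4.12), we have $H^2\ge A_1$ below $A_1$, and $y$ cannot reach $1$ at any positive $A$. Thus $\kappa$ is admissible, a contradiction. Hence $H\to0$, and in particular $\kappa_*>0$.

*Asymptotics.* Since $H$ is bounded for $A\le3$, we have $z\to\infty$ as $A\to0$. By (4.10), (4.3) and (4.4), the functions $y$, $J$ and $\Pi$ all tend to $1$. By (4.11), every limit point of $N$ lies in $[1/A_+,1/A_-]$.

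Equation (4.7) becomes $\sigma'=2(1-N)-4\sigma+o(1)$. Hence
$$
\liminf_{z\to\infty}\sigma\ge\frac12\Big(1-\frac1{A_-}\Big). \tag{4.13}
$$
By (4.6) and (4.1),
$$
\liminf_{A\to0}\frac{d(H^2)}{dA}\ge\frac12\Big(\frac6{A_+}-\frac3{A_-}-1\Big)>0.
$$
Together with (4.12), this gives $H^2\asymp A$. Then $(A^{-1/2})'=HA^{-1/2}\asymp1$, so $A\asymp z^{-2}$.

*The mass ratio.* At a critical point of $\sigma$, put $j=J/y\in[0,1)$. Equation (4.7) gives $N=1-(1+j)\sigma$. With (4.4), this implies
$$
\int G\,(E\pm w)^2\,\frac{dw}E=2\Pi+AN\pm2J=j(y\pm1)^2.
$$
Since $A=(E+w)(E-w)$, the Cauchy–Schwarz inequality yields $AN\le j(y^2-1)=j\sigma A$. Therefore $\sigma\ge1/(1+2j)>1/3$ at every critical point. The right side of (4.13) is less than $1/3$, and $\sigma=1$ near the axis. So the right side of (4.13) is a lower bound for $\sigma$ everywhere. ∎

### 4.3 Smoothness across the past light cone: Proof of Theorem 4.1

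Take $\kappa=\kappa_*$. For finite $z$, the solution is smooth by Lemma 4.1, and it is flat near the axis. Over compact sets of $(\tau,z)$, the function $\tau_0$ is bounded on the support of $F(E^2)$, so $l\asymp1$ on the support of $f$. It remains to attach the cone $\{z=\infty\}$.

*Step 1: Extension of the metric.* Put $x=\int_z^\infty A\,d\bar z$. For large $z$ we have $x\asymp1/z$ and $A\asymp x^2$. With $\chi=\psi-z$,
$$
g=e^{-2u+2\chi}\big(-A\,du^2+2\,du\,dx+g_{\mathbb S^2}\big). \tag{4.14}
$$
For small $x$, the support of $G$ splits into two branches $w=\pm W$, where $W=\sqrt{E^2-A}$ is bounded away from zero. Define
$$
\vartheta(x,E)=\Theta(A,W)-z,\qquad \zeta=e^{-4z}/A.
$$
The values of $G$ on the two branches are
$$
G_+=\kappa F(E^2)e^{2\vartheta-2\chi},\qquad G_-=A\zeta\,\kappa F(E^2)e^{-2\vartheta-2\chi}.
$$
Moreover,
$$
J=\int(G_+-G_-)E\,dE,\qquad \Pi=\int(G_++G_-)W\,dE.
$$
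The unknown $Y=(A,\chi,\vartheta)$ satisfies
$$
A_x=2H,\qquad \chi_x=-\frac{y-1}A,\qquad \vartheta_x=-\frac1{W(E+W)}. \tag{4.15}
$$
The apparent singularity in the second equation cancels. Indeed, (4.4) says that $(y-1)(y+1+2J)=A+2\Pi-2J$. Hence
$$
\frac{y-1}A=\frac1{y+1+2J}\Big(1-2\int\frac{G_+}{E+W}\,dE+2\int\frac{G_-}A\,(E+W)\,dE\Big). \tag{4.16}
$$
With (4.3) and (4.16), the system (4.15) takes the form $Y_x=\mathcal F(Y,\zeta)$. For each $k$, regard $Y$ as an element of $\mathbb R^2\times C^k([\sqrt{A_-},\sqrt{A_+}])$. Then $\mathcal F$ is smooth near every point with $A=\zeta=0$.

Since $0<(y-1)/A\le1/2$, the right sides of (4.15) are bounded. So $Y$ has a limit as $x\downarrow0$. The functions $\zeta_n=\zeta A^{-n}$ all tend to zero, because $A\asymp z^{-2}$. They satisfy
$$
\partial_x\zeta_n=\big(4-2(n+1)H\big)\zeta_{n+1}.
$$
By induction, $\partial_x^nY$ is a smooth function of $(Y,\zeta_0,\dots,\zeta_{n-1})$. Likewise, $\partial_x^n\zeta$ is a linear combination of the $\zeta_i$ with bounded coefficients. Thus $Y$ is smooth up to $x=0$, and $\zeta$ vanishes there to infinite order.

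For small $x<0$, set $\zeta=0$ and solve $Y_x=\mathcal F(Y,0)$. The last equation of (4.15) preserves smoothness in $E$. This extends $Y$, and hence the metric (4.14), smoothly across $x=0$.

*Step 2: Extension of the Vlasov field.* On the two branches,
$$
\tau_0=u-\vartheta\quad(w>0),\qquad \tau_0=u+2z+\vartheta\quad(w<0).
$$
In the coordinates $(u,x)$ we have $p_u=-lE$ and $p_x=l/(E+w)$. Consequently
$$
E=\frac12\Big(\frac l{p_x}+\frac{Ap_x}l\Big),\qquad w=\frac12\Big(\frac l{p_x}-\frac{Ap_x}l\Big).
$$
Where $p_x>0$, the component $p_x$ and the angular components of the momentum are smooth coordinates on the null cone. Let $u$ range over a compact interval.

On the branch $w>0$, the function $\tau_0$ is smooth and bounded. Hence $l\asymp p_x\asymp1$ on the support of $f$, and formula (4.2) extends smoothly across $x=0$.

On the branch $w<0$, we have $\tau_0\asymp1/x$ as $x\downarrow0$. On the support of $f$ this gives
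$$
l\asymp x^2\asymp A,\qquad p_x=\frac{l(E+W)}A\asymp1.
$$
These momenta therefore stay in a compact set of nonzero null covectors. Every derivative of this part of (4.2) is bounded by a power of $1/x$ times $e^{-2\tau_0}$, and $e^{-2\tau_0}\le e^{-c_0/x}$ for some $c_0>0$. So this part extends smoothly by zero to $x\le0$.

We check that the extension solves (1.1). Since $A$ is smooth and $A\asymp x^2$ for $x>0$, we also have $A>0$ for small $x<0$. Define $z$ there by $dz=-dx/A$, and put $\tau=u+z$, $\psi=\chi+z$ and $\Theta=\vartheta+z$. Then (4.3) holds, together with
$$
A'=-2AH,\qquad \psi'=y,\qquad \mathcal X\Theta=E,
$$
now with only the branch $w>0$ present. These are the only relations used to verify the Vlasov and Einstein equations in Section 4.1. The equations hold at $x=0$ by continuity.

*Step 3: Double null coordinates.* The ingoing radial null curves solve $dx/du=A/2$, and $\{x=0\}$ is one of them. Near this curve, let $V$ be the function which is constant on ingoing null curves and equals $-x$ at $u=0$. It is a smooth null coordinate in a neighborhood of $\{x=0\}$.

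For $x>0$ we have $V=\mathcal V(v)$, where $\mathcal V$ is defined for large $v$ and has positive derivative. Extend $\mathcal V$ to a diffeomorphism $\mathbb R\to(-\infty,0)$ and put $U=\mathcal V(u)$. In the coordinates $(U,V)$, the axis is $\{U=V\}$. The solution is smooth, with smooth axis, on a neighborhood of
$$
\mathcal D=\{-1\le U\le V\le0\}\setminus\{(0,0)\}.
$$
Properties 2 and 3 were established above, so the solution is regular on $\mathcal D$. Property 1 follows from Proposition 4.1 and (4.1).

Finally, fix $z$ with $A(z)<A_+$ and let $\tau\to\infty$. This timelike curve tends to $O=(0,0)$, and $r\to0$ along it. Matter is present on the curve, so
$$
Ric_{\alpha\beta}Ric^{\alpha\beta}=64\pi^2\iint f(p)f(\bar p)\,g(p,\bar p)^2\,\frac{d^3p}{p^0}\frac{d^3\bar p}{\bar p^0}>0.
$$
Translations in $\tau$ are homotheties, so this quantity equals a positive constant times $r^{-4}$. This proves property 4. ∎
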